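\documentclass{article}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\Div}{\mathrm{div}\,}
\newcommand{\curl}{\mathrm{curl}\,}
\newcommand{\dt}{\partial_t}
\newcommand{\one}{\mathbf{1}}
\newcommand{\G}{\Gamma}
\newcommand{\qed}{\hfill$\square$\vskip0.3cm}
\newcommand{\proof}{\noindent{\bf Proof.} }
\newcommand{\step}[1]{\vskip0.2cm\noindent{\bf #1}}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}

\title{Endpoint higher derivatives estimate for weak solutions of the 3D Navier-Stokes equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\noindent{\bf Abstract:} We show that the derivatives of order $d>1$ of a suitable weak solution of the 3D Navier-Stokes equation are controlled by the energy dissipation in the Lebesgue space $L^{4/(d+1)}$. At this exponent only bounds in larger Lorentz spaces were known, even for smooth solutions. When $d<11$ no energy inequality is needed. In particular, every weak solution in the energy space satisfies $\nabla^2u\in L^{4/3}_{loc}$ and $\nabla^3u\in L^1_{loc}$. The estimate is global in space and invariant under scaling. Examples made of vortex rings show that its exponent and its Lorentz index are optimal, and that it is false for $d<1$. The proof selects the blow-up scale separately on each Lagrangian trajectory.

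\section{Introduction}

This paper deals with the integrability of the higher derivatives of solutions to the incompressible Navier-Stokes equation
\begin{equation}\label{NS}
\dt u+\Div(u\otimes u)+\nabla P-\Delta u=0,\qquad \Div u=0,\qquad t\in(0,T),\ x\in\R^3,
\end{equation}
where $0<T\leq\infty$. By a \emph{weak solution} we mean any
$$u\in L^\infty(0,T;L^2(\R^3))\cap L^2(0,T;\dot H^1(\R^3))$$
that solves (\ref{NS}) in the sense of distributions with $P=(-\Delta)^{-1}\Div\Div(u\otimes u)$. We always take $u$ weakly continuous in time with values in $L^2$, and we write
$$u^0=u(0,\cdot),\qquad \DD=\int_0^T\!\!\int_{\R^3}|\nabla u|^2\,dx\,dt.$$
The solutions of Leray \cite{Leray} and Hopf \cite{Hopf} satisfy the energy inequality, so that $2\DD\leq\|u^0\|_{L^2}^2$ for them. Following Caffarelli, Kohn and Nirenberg \cite{CKN}, a weak solution is \emph{suitable} if
\begin{equation}\label{LEI}
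\dt\frac{|u|^2}2+\Div\Big(u\Big(\frac{|u|^2}2+P\Big)\Big)+|\nabla u|^2-\Delta\frac{|u|^2}2\leq0
\end{equation}
in the sense of distributions. Smooth weak solutions are suitable.

We denote by $D^d$ any of the operators $(-\Delta)^{\alpha/2}\nabla^n$ with $\alpha\geq0$ and $n+\alpha=d$, and by $u=\sum_{k\in\Z}u_k$ the Littlewood-Paley decomposition in $x$. Our main result is the following.

\begin{theo}\label{main}
Let $d>1$ be a real number and let
$$p=\frac4{d+1}.$$
There is a constant $C$, depending only on $d$, with the following property. Let $u$ be a weak solution of (\ref{NS}) on $(0,T)$. Assume either that $u$ is suitable, or that $d<11$. Then the series $D^du=\sum_kD^du_k$ converges absolutely almost everywhere, and
\begin{equation}\label{est}
\int_0^T\!\!\int_{\R^3}\Big(|D^du|-Ct^{-\frac{d+1}2}\Big)_+^p\,dx\,dt\leq C\,\DD.
\end{equation}
The same bound holds with $\sum_k|D^du_k|$ in place of $|D^du|$.
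\end{theo}

If $u$ also satisfies the energy inequality, it follows that for every measurable set $\Omega\subset(t_0,T)\times\R^3$
\begin{equation}\label{estloc}
\|D^du\|_{L^p(\Omega)}^p\leq C\big(\|u^0\|^2_{L^2}+t_0^{-2}|\Omega|\big),\qquad p=\frac4{d+1}.
\end{equation}
For $d\leq3$ we have $p\geq1$, so the series converges in $L^1_{loc}$ and its sum is the derivative in the sense of distributions. Hence \emph{every} weak solution satisfies
$$\nabla^2u\in L^{4/3}_{loc}((0,T)\times\R^3),\qquad \nabla^3u\in L^1_{loc}((0,T)\times\R^3).$$
For $d>3$, the sum is the usual derivative whenever $u(t)\in H^d$. By Leray's structure theorem, this is the case for almost every $t$ if $u$ is suitable or satisfies the strong energy inequality.

Let us compare with earlier work. Second derivatives were bounded in $L^{4/3-\varepsilon}$ by Constantin \cite{Constantin}, and in $L^{4/3,\infty}$ by Lions \cite{Lions}. Vasseur \cite{Vasseur} introduced a blow-up method along trajectories, and bounded $\nabla^nu$ in $L^{q}_{loc}$ for $q<4/(n+1)$ when $u$ is smooth. Choi and Vasseur \cite{CV} obtained weak type bounds at the exponent $4/(d+1)$. Their result covers smooth solutions and, when $d<3$, weak solutions obtained from Leray's approximation. Vasseur and Yang \cite{VY} used the maximal function of \cite{Yang1} to bound $\nabla^{n-1}\curl u$ locally in $L^{p,q}$, $p=4/(n+1)$, for every $q>p$. This holds for smooth solutions, and for suitable ones when $n=2$. They left open the case $q=p$. Weak type trace and mixed norm estimates are due to Yang \cite{Yang2}, and a recent account of the subject is given in \cite{WWWZ}. Theorem \ref{main} gives $q=p$ at every order and for the velocity itself. It also removes the suitability assumption up to the tenth derivatives.

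For $0\leq d\leq1$, interpolation in the energy space bounds $D^du$ in $L^{10/(2d+3)}$. The question of continuing the line $p=4/(d+1)$ below $d=1$ is raised in \cite{Vasseur}. At $d=0$ it would lead to $L^4$, and so to the energy equality. Our second result shows that (\ref{est}) has no such continuation, and that it cannot be improved for $d\geq1$.

\begin{theo}\label{sharp}
Let $d\geq0$, $\kappa\geq0$, and
$$p_d=\min\Big\{\frac4{d+1},\frac{10}{2d+3}\Big\}.$$
Consider the functions $f_u=(|D^du|-\kappa t^{-(d+1)/2})_+$ on $(0,\infty)\times\R^3$, where $u$ ranges over the global smooth solutions with $\|u^0\|_{L^2}\leq1$. This family is unbounded in $L^p$ for every $p_d<p<\infty$. If $d\geq1$, it is also unbounded in $L^{p_d,q}$ for every $0<q<p_d$.
\end{theo}

Thus $p_d$ is the best exponent at every order $d\geq0$. Two questions remain. First, we do not treat $d\geq11$ for solutions that are not suitable. The obstruction is described at the end of Section \ref{sec_global}. Second, the examples of Theorem \ref{sharp} concentrate near $t=0$. They do not exclude a bound with a larger exponent on a fixed compact subset of $\{t>0\}$.

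We now explain the idea of the proof. Under the scaling
\begin{equation}\label{scaling}
u^\ell(t,x)=\ell^{-1}u(\ell^{-2}t,\ell^{-1}x),
\end{equation}
both sides of (\ref{est}) are multiplied by $\ell$. The blow-up method shows that the points where $u$ is not regular at scale $r$ have measure at most $Cr^4\DD$. To get (\ref{est}), one must sum over dyadic $r$ without spending $\DD$ at each scale. This is impossible for a general integrable density, which may concentrate near a set of parabolic dimension one. For a density that depends on time only, however, the corresponding sum does converge (Lemma \ref{oneD}).

We therefore take maximal functions in $x$ first. They give an integrable function $F$ whose value at a point controls $u$ and $P$ on all the balls around that point. We then read $F$ along the exact trajectories of $u$, which, unlike the mollified ones, do not depend on the scale. When (\ref{LEI}) is not available, we replace partial regularity by a system of inequalities between the blocks $u_k$, written on cells that follow the flow.

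Several tools are borrowed. The moving frame and the treatment of the mean pressure gradient come from \cite{Vasseur}. Maximal functions of $\nabla u$ and $\nabla^2P$ serve as pivot quantities in \cite{CV}. The gain from a subquadratic power of $\nabla u$ is exploited in \cite{VY}, whose local theorem we quote. Lemma \ref{lip} is a variant of the Lipschitz estimate of Crippa and De Lellis \cite{CDL}. Estimating dyadic blocks along a flow is a familiar device for transport-diffusion equations \cite{BCD}.

Section \ref{sec_prelim} contains the notations and two lemmas. Section \ref{sec_traj} introduces the pivot quantity, the trajectories and the cells. The local estimates, with and without (\ref{LEI}), are in Section \ref{sec_local}. Theorem \ref{main} is proved in Section \ref{sec_global}, and Theorem \ref{sharp} in Section \ref{sec_sharp}.

\section{Preliminaries and notations}\label{sec_prelim}

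We write $B_r=B(0,r)$ and $Q_r=(-r^2,0)\times B_r$. The Hardy-Littlewood maximal operator in $x$ is $M$, and the Leray projector is $\PP$. We fix a radial function $\phi\in C^\infty_c(B_1)$ with $\phi\geq0$ and $\int\phi=1$, and set $\phi_r=r^{-3}\phi(\cdot/r)$.

Let $\chi$ be smooth and radial, equal to $1$ on $B_1$ and supported in $B_2$. Let $S_k$ be the Fourier multiplier with symbol $\chi(2^{-k}\xi)$, let $\Delta_k=S_k-S_{k-1}$, and let $u_k=\Delta_ku$. The spectrum of $u_k$ lies in $\{2^{k-1}\leq|\xi|\leq2^{k+1}\}$.

By monotone convergence and (\ref{scaling}), it is enough to prove Theorem \ref{main} for $T=1$. From now on $u$ is a weak solution on $(0,1)$. We define
$$m=\big(M(|\nabla u|^{12/7})\big)^{7/12},\qquad F(t,x)=m(t,x)^2+\sup_{r>0,\ |y-x|\leq r}|\phi_r*\nabla^2P(t,y)|.$$
We fix a Borel representative of $u$. Let $\mathcal L$ be the set of $(t,x)$ such that $u(t)\in H^1$ and $u(t,x)$ is the limit of the averages of $u(t)$ on $B(x,r)$ as $r\to0$. This set has full measure.

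\begin{lemm}\label{pointwise}
For $(t,x),(t,x')\in\mathcal L$, $r>0$ and $k\in\Z$, we have
\begin{align}
&\Big(r^{-3}\int_{B(x,r)}|u(t,y)-u(t,x)|^4\,dy\Big)^{1/4}\leq Cr\,m(t,x),\label{pu}\\
&|u(t,x)-u(t,x')|\leq C|x-x'|\,(m(t,x)+m(t,x')),\label{plip}\\
&\inf_{h\ \mathrm{affine}}\Big(r^{-3}\int_{B(x,r)}|P(t,y)-h(y)|^2\,dy\Big)^{1/2}\leq Cr^2F(t,x),\label{pP}\\
&|D^du_k(t,x)|\leq C2^{k(d-1)}m(t,x).\label{plow}
\end{align}
\end{lemm}

\proof The Sobolev exponent of $12/7$ is $4$. So the Sobolev-Poincar\'e inequality gives (\ref{pu}) with the average on $B(x,r)$ in place of $u(t,x)$. The averages on $B(x,2^{-i}r)$ and $B(x,2^{-i-1}r)$ then differ by at most $C2^{-i}r\,m(t,x)$. Summing in $i$ gives (\ref{pu}). For (\ref{plip}), take $r=|x-x'|$ and use (\ref{pu}) to compare both values with the average on $B(x,r)\subset B(x',2r)$.

For the pressure, let $c=u(t,x)$ and
$$P_1=(-\Delta)^{-1}\Div\Div\big(\one_{B(x,2r)}(u-c)\otimes(u-c)\big).$$
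By (\ref{pu}), $\|P_1\|_{L^2}\leq Cr^{7/2}m(t,x)^2$. Since $\Div u=0$, the function $P_2=P-P_1$ is harmonic in $B(x,2r)$. For $y\in B(x,r)$, the mean value property gives
$$|\nabla^2P_2(y)|=|\phi_r*\nabla^2P(y)-(\nabla^2\phi_r)*P_1(y)|\leq CF(t,x).$$
Taking for $h$ the first order Taylor polynomial of $P_2$ at $x$ yields (\ref{pP}).

Finally, $D^du_k=2^{k(d-1)}\,8^k\psi(2^k\cdot)*\nabla u$ for a Schwartz function $\psi$, and $M(|\nabla u|)\leq m$. This gives (\ref{plow}).\qed

The next lemma performs the summation over scales.

\begin{lemm}\label{oneD}
Let $g\in L^1(\R)$ be nonnegative, let $\eta>0$, and set
$$\tau(t)=\sup\Big\{h>0:\ h\int_{t-h}^tg\leq\eta\Big\}\in(0,\infty].$$
Then
$$\int_\R\frac{dt}{\tau(t)^2}\leq\frac2\eta\int_\R g.$$
\end{lemm}

\proof Let $G(s,t)=\int_s^tg$ and $E_s=\{t>s:\ (t-s)G(s,t)\leq\eta\}$. The set $E_s$ is an interval with left endpoint $s$. For $t'\in E_s$ we have
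$$\int_s^{t'}G(s,t)\,dt\leq(t'-s)G(s,t')\leq\eta.$$
Hence $\int_{E_s}G(s,t)\,dt\leq\eta$.

If $\tau(t)<\infty$, then $\tau(t)G(t-\tau(t),t)=\eta$ by continuity, and $t\in E_s$ for all $s\in(t-\tau(t),t)$. Therefore
$$\frac{\eta^2}{\tau(t)^2}=G(t-\tau(t),t)^2=2\int_{t-\tau(t)}^tg(s)G(s,t)\,ds\leq2\int_\R g(s)G(s,t)\one_{E_s}(t)\,ds.$$
We integrate in $t$ and use Fubini's theorem.\qed

\section{Blow-up along the exact trajectories}\label{sec_traj}

For suitable solutions we rely on the following local result of Vasseur and Yang. It is Lemma 3.1 of \cite{VY} with the parameter $\delta$ of that lemma fixed, combined with H\"older's inequality. Here, as in \cite{VY}, suitability is meant locally, so that the statement applies in accelerated frames.

\begin{prop}[\cite{VY}]\label{propVY}
There are $\bar\eta>0$ and constants $C_n$, depending only on $\phi$, with the following property. If $v$ is a suitable weak solution in $(-9,0)\times\R^3$ such that
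$$\int\phi(y)v(s,y)\,dy=0\quad\mbox{for a.e. }s,\qquad\int_{Q_3}|\nabla v|^2\leq\bar\eta,$$
then $\|\nabla^n\curl v\|_{L^\infty(Q_{r_n})}\leq C_n$ for all $n\geq0$, where $r_n=8^{-n-2}$.
\end{prop}

Our pivot quantity is $F$. Since $M$ is bounded on $L^{7/6}$, we have $\int m^2\,dx\leq C\int|\nabla u|^2\,dx$. By the div-curl lemma \cite{CLMS}, $\Delta P=-\sum_{i,j}\partial_iu^j\partial_ju^i$ belongs to the Hardy space $\mathcal H^1$, with norm at most $C\|\nabla u(t)\|^2_{L^2}$. The Riesz transforms preserve $\mathcal H^1$, and the smooth nontangential maximal function maps $\mathcal H^1$ into $L^1$ \cite{FS}. Hence
$$\int_0^1\!\!\int_{\R^3}F\,dx\,dt\leq C\DD.$$

The field $u$ is divergence free and belongs to $L^2(0,1;H^1)$. By DiPerna and Lions \cite{DL}, there is a measurable map $(t,a)\mapsto X_a(t)$ with two properties:
\begin{itemize}
\item for almost every $a\in\R^3$, the curve $X_a$ is absolutely continuous on $[0,1]$, and $\dot X_a(t)=u(t,X_a(t))$ for almost every $t$;
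\item for every $t$, the map $a\mapsto X_a(t)$ preserves the Lebesgue measure.
\end{itemize}
We write $m_a(t)=m(t,X_a(t))$ and $F_a(t)=F(t,X_a(t))$, extended by $0$ outside $(0,1)$. We call $a$ a \emph{label} if the first property holds, $F_a\in L^1$, and $(t,X_a(t))\in\mathcal L$ for almost every $t$. Almost every $a$ is a label. Given $\eta>0$, let $\tau_a$ be the function associated with $F_a$ in Lemma \ref{oneD}. Then
\begin{equation}\label{tau}
\int_{\R^3}\int_\R\frac{dt\,da}{\tau_a(t)^2}\leq\frac2\eta\int_{\R^3}\int_0^1F_a\,dt\,da\leq\frac C\eta\DD.
\end{equation}

The rest of this section is needed only for solutions that are not suitable. We say that a label $a$ is \emph{tame} on an interval $J\subset[0,1]$ if $\int_Jm_a\leq\delta$, where $\delta$ is the universal constant of the next lemma. The right endpoint of $J$ is denoted by $t_J$.

\begin{lemm}\label{lip}
If $\delta$ is small enough, the following holds. For $a,a'$ tame on $J$, the difference $Z=X_a-X_{a'}$ satisfies
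\begin{equation}\label{gron}
|Z(t)-Z(s)|\leq\tfrac14|Z(s)|,\qquad s,t\in\overline J.
\end{equation}
Moreover, there are bijections $\Phi^J_t$ of $\R^3$, $t\in J$, jointly Borel in $(t,x)$, such that
\begin{equation}\label{bilip}
\tfrac12|x-y|\leq|\Phi^J_t(x)-\Phi^J_t(y)|\leq\tfrac32|x-y|,
\end{equation}
and $\Phi^J_t(X_a(t_J))=X_a(t)$ for every label $a$ that is tame on $J$.
\end{lemm}

\proof By (\ref{plip}), $|\dot Z|\leq C(m_a+m_{a'})|Z|$. Gronwall's lemma gives (\ref{gron}) as soon as $e^{2C\delta}\leq5/4$. So the map $X_a(t_J)\mapsto X_a(t)-X_a(t_J)$ is well defined and $\frac14$-Lipschitz on the set $E=\{X_a(t_J):\ a\mbox{ tame on }J\}$.

We extend each of its components $f$ to $\R^3$ by the formula $\inf_z(f(z)+\frac14|x-z|)$, where $z$ runs over a fixed countable dense subset of $E$. (If $E$ is empty we take $0$.) The resulting map $\Psi_t$ is $\frac12$-Lipschitz and jointly Borel. We set $\Phi_t^J=\mathrm{Id}+\Psi_t$, which is onto by the contraction principle.\qed

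For $k\geq0$, the intervals of \emph{level} $k$ are the intervals $((i-1)4^{-k},i4^{-k}]$ with $1\leq i\leq4^k$. Given such an interval $I$ and a half-open dyadic cube $V$ of side $2^{-k}$, the set
$$\G=\{(t,\Phi^I_t(x)):\ t\in I,\ x\in V\}$$
is called a \emph{cell} of level $k=k(\G)$ over $I$. We write $x_\G$ for the center of $V$. The cells of a given level form a Borel partition of $(0,1]\times\R^3$. By (\ref{bilip}), each time slice of $\G$ has measure at most $4\cdot8^{-k}$, so that $|\G|\leq4\cdot32^{-k}$.

Let $L\geq64$ be an integer, and let $0<\eta<1$ satisfy $4L\eta\leq\delta^2$. Both will be chosen in Section \ref{sec_global}. For $I$ of level $k$ we set
$$\widehat I=\{t\in[0,1]:\ |t-t_I|\leq2L4^{-k}\}.$$
A label $a$ is \emph{good for} $I$ if
\begin{equation}\label{good}
4^{-k}\int_{\widehat I}F_a\leq\eta.
\end{equation}
By the Cauchy-Schwarz inequality, such a label is tame on $\widehat I$. The cell $\G$ is \emph{good} if some label that is good for $I$ satisfies $X_a(t_I)\in V$. In that case we fix one such label $a_\G$. Otherwise $\G$ is \emph{bad}.

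\begin{lemm}\label{packing}
We have
$$\sum_{\G\ \mathrm{bad}}2^{-k(\G)}\leq CL^2\eta^{-1}\DD.$$
\end{lemm}

\proof Let $n_k(a)$ be the number of intervals of level $k$ for which $a$ is not good. If $I$ is one of them and $2L<4^k(t-t_I)\leq2L+1$, then $\widehat I\subset[t-5L4^{-k},t]$, and so $\tau_a(t)\leq5L4^{-k}$. These sets of times have length $4^{-k}$, and they are disjoint as $I$ varies. Thus
$$\sum_k4^kn_k(a)\leq\sum_k16^k\,|\{\tau_a\leq5L4^{-k}\}|\leq CL^2\int_\R\tau_a^{-2}\,dt.$$
Since $a\mapsto X_a(t_I)$ preserves the measure, the number of bad cells over $I$ is at most $8^k|\{a:\ a\mbox{ is not good for }I\}|$. The sum in the statement is therefore at most $\int\sum_k4^kn_k(a)\,da$. We conclude by (\ref{tau}).\qed

\section{Local study}\label{sec_local}

We first show that, for a suitable solution, the smallness of $F$ on a single trajectory gives regularity.

\begin{prop}\label{loc1}
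There is a universal $\eta_0>0$ with the following property. Let $u$ be suitable, let $a$ be a label, and let $0<16r^2\leq t<1$. Assume that $(t,X_a(t))\in\mathcal L$ and
$$r^2\int_{t-16r^2}^tF_a\leq\eta_0,\qquad m_a(t)\leq r^{-2}.$$
Then for all integers $n\geq1$ and $k$ with $2^kr\geq1$,
$$|D^du_k(t,X_a(t))|\leq C_{d,n}\,2^{k(d+1)}(2^kr)^{-n}.$$
\end{prop}

\proof We write $x=X_a(t)$, and we take $\eta_0\leq1$.

\step{Step 1: The frame.} By (\ref{NS}) and the bound on $u$ in $L^\infty(L^2)$, the field $\phi_r*u$ is bounded and Lipschitz in space and time. Let $Y$ solve
$$\dot Y(s)=(\phi_r*u)(s,Y(s)),\qquad Y(t)=x.$$
Then $\ddot Y\in L^\infty$. As long as $|Y-X_a|\leq r$, estimate (\ref{pu}) gives $|\dot Y-\dot X_a|\leq Cr\,m_a$. Moreover $\int_{t-16r^2}^tm_a\leq4\sqrt{\eta_0}$. For $\eta_0$ small, a continuity argument therefore shows that $|Y-X_a|\leq r$ on $[t-16r^2,t]$.

For $-16<s<0$ we put $t_s=t+r^2s$ and
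\begin{align*}
v(s,y)&=r\,u(t_s,Y(t_s)+ry)-r\,\dot Y(t_s),\\
\Pi(s,y)&=r^2P(t_s,Y(t_s)+ry)+r^3\,y\cdot\ddot Y(t_s)-c(s),
\end{align*}
where $c(s)$ is chosen so that $\int_{B_4}\Pi\,dy=0$. By scaling and Galilean invariance, $(v,\Pi)$ satisfies (\ref{NS}) and (\ref{LEI}). By construction $\int\phi\,v\,dy=0$.

\step{Step 2: Velocity and pressure.} Let $g(s)=r^4F_a(t_s)$, so that $\int_{-16}^0g\leq\eta_0$. We have $B(Y,4r)\subset B(X_a,5r)$. Hence (\ref{pu}) and (\ref{pP}) give, for almost every $s$,
$$\|v(s)\|^2_{L^4(B_4)}\leq Cg(s),\qquad\|\Pi(s)-z(s)\cdot y\|_{L^2(B_4)}\leq Cg(s)$$
for some $z(s)\in\R^3$. Testing the equation against $\phi$ yields
$$\int\big((v\cdot\nabla\phi)\,v+\Pi\,\nabla\phi+v\,\Delta\phi\big)\,dy=0.$$
Since $\int(z\cdot y)\nabla\phi\,dy=-z$, we obtain $|z|\leq C(g+\sqrt g)$. Consequently
$$\int_{Q_4}|v|^2\leq C\eta_0,\qquad\big\||v|^2+|\Pi|\big\|_{L^1(-16,0;L^2(B_4))}\leq C\sqrt{\eta_0}.$$

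\step{Step 3: Dissipation.} Let $\zeta$ be a smooth cut-off function, equal to $1$ on $Q_3$ and vanishing near the parabolic boundary of $Q_4$. The quantity $A=\|\zeta v\|_{L^\infty(L^2)}$ is finite. Testing (\ref{LEI}) against $\zeta^2$ gives
$$A^2+\int_{Q_3}|\nabla v|^2\leq C\int_{Q_4}|v|^2+C\int_{Q_4}|\zeta v|\,(|v|^2+|\Pi|)\leq C\eta_0+CA\sqrt{\eta_0}.$$
So $\int_{Q_3}|\nabla v|^2\leq C\eta_0\leq\bar\eta$ if $\eta_0$ is small, and Proposition \ref{propVY} applies. By weak continuity in time, its conclusion persists at $s=0$. For $\omega=\curl u(t)$, this means that
$$|\nabla^i\omega|\leq C_ir^{-i-2}\quad\mbox{on }B(x,r_nr),\qquad0\leq i\leq n.$$

\step{Step 4: Dyadic blocks.} By the Biot-Savart law, $D^du_k(t)=2^{k(d-1)}\psi_k*\omega$. Here $\psi_k=8^k\psi(2^k\cdot)$, and $\psi$ is a Schwartz function whose moments all vanish. Let $\zeta_1$ be a standard cut-off function of $B(x,r_nr)$, equal to $1$ on $B(x,r_nr/2)$. Taylor's formula and the decay of $\psi$ give, respectively,
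\begin{align*}
|\psi_k*(\zeta_1\omega)(x)|&\leq C2^{-kn}\|\nabla^n(\zeta_1\omega)\|_{L^\infty}\leq C(2^kr)^{-n}r^{-2},\\
|\psi_k*((1-\zeta_1)\omega)(x)|&\leq C(2^kr)^{-n}M(|\omega|)(x)\leq C(2^kr)^{-n}r^{-2}.
\end{align*}
The result follows since $r^{-2}\leq4^k$.\qed

The second local estimate holds for every weak solution. It uses neither (\ref{LEI}) nor Proposition \ref{propVY}.

\begin{prop}\label{loc2}
There are $c>0$ and $C=C(d)$ with the following property. Let $a$ be a label, let $k\in\Z$, and set
$$W(s,y)=(1+2^k|y-X_a(s)|)^{-10}.$$
If $0\leq s<t\leq1$ and $|x-X_a(t)|\leq3\cdot2^{-k}$, then
\begin{align*}
&2^{-k}|u_k(t,x)|+2^{-k(d+1)}|D^du_k(t,x)|\leq Ce^{-c4^k(t-s)}\,4^k\int_{\R^3}W|u_k|(s,y)\,dy\\
&\qquad\qquad+C\,8^k\int_s^t\!\!\int_{\R^3}W\Big(2^{-k}m_a\sum_{|j-k|\leq3}|u_j|+\sum_{j\geq k-3}|u_j|^2\Big)\,dy\,ds'.
\end{align*}
\end{prop}

\proof Let $v(t,y)=u(t,X_a(t)+y)-\dot X_a(t)$. Constants are annihilated by $\Delta_j$, so $v_j(t,y)=u_j(t,X_a(t)+y)$. By (\ref{NS}), $u_k$ is Lipschitz in time with values in every $H^n$. Hence $v_k$ is absolutely continuous with values in these spaces, and
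\begin{equation}\label{blockeq}
\dt v_k-\Delta v_k=-\Delta_k\PP\,\Div(v\otimes v).
\end{equation}

Write $v=h+\sum_{j\geq k-3}v_j$ with $h=S_{k-4}v$. Summing (\ref{pu}) over dyadic annuli, we get for almost every $t$
$$|h(t,y)|\leq C(1+2^k|y|)^5\int\frac{8^k|v(t,z)|}{(1+2^k|z|)^5}\,dz\leq C(1+2^k|y|)^5\,2^{-k}m_a(t).$$
In view of their spectra, the following products and their transposes are annihilated by $\Delta_k$:
$$h\otimes h,\qquad h\otimes v_j\ \ (j>k+3),\qquad v_i\otimes v_j\ \ (i\geq k-3,\ j\geq i+7).$$
So in (\ref{blockeq}) we may replace $v\otimes v$ by a tensor $N$ such that
$$|N|\leq2|h|\sum_{|j-k|\leq3}|v_j|+13\sum_{j\geq k-3}|v_j|^2.$$

Let $\widetilde\Delta_k=\Delta_{k-1}+\Delta_k+\Delta_{k+1}$, so that $v_k=\widetilde\Delta_kv_k$. For $\sigma\geq0$, consider the operators $e^{\sigma\Delta}\widetilde\Delta_k$ and $2^{-k}e^{\sigma\Delta}\Delta_k\PP\,\Div$, together with their compositions with $2^{-kd}D^d$. Their symbols are smooth and supported where $|\xi|\sim2^k$. Integration by parts in $\xi$ bounds their kernels by
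$$Ce^{-c4^k\sigma}\,8^k(1+2^k|y|)^{-15}.$$
It remains to write Duhamel's formula for (\ref{blockeq}) between $s$ and $t$, and to evaluate it at $x-X_a(t)$.\qed

\section{From local to global}\label{sec_global}

Both cases of Theorem \ref{main} end with the same summation. Let $(t,x)\in\mathcal L$, $\beta>d+1$ and $\Lambda>0$. Suppose that
\begin{equation}\label{decay}
m(t,x)\leq\Lambda^2,\qquad|D^du_k(t,x)|\leq C2^{k(d+1)}(2^{-k}\Lambda)^\beta\quad\mbox{whenever }2^k\geq\Lambda.
\end{equation}
For $2^k<\Lambda$ we use (\ref{plow}). Since $d>1$, both geometric series converge, and
\begin{equation}\label{sum}
\sum_{k\in\Z}|D^du_k(t,x)|\leq C\Lambda^{d+1}.
\end{equation}

\subsection*{Suitable solutions}

Define $\tau_a$ with $\eta=\eta_0$. For a label $a$ and a time $t\in(0,1)$ with $(t,X_a(t))\in\mathcal L$, set
$$\frac1r=\Lambda=4\big(\tau_a(t)^{-1/2}+m_a(t)^{1/2}+t^{-1/2}\big).$$
Then $16r^2\leq\min(\tau_a(t),t)$, so the assumptions of Proposition \ref{loc1} hold. That proposition, with $n>d+1$, gives (\ref{decay}) at $(t,X_a(t))$. By (\ref{sum}), and since $p(d+1)=4$,
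$$\Big(\sum_k|D^du_k(t,X_a(t))|-Ct^{-\frac{d+1}2}\Big)_+^p\leq C\big(\tau_a(t)^{-2}+F_a(t)\big).$$
We integrate in $t$ and $a$. The flow preserves the measure, so (\ref{tau}) proves Theorem \ref{main} in this case.

\subsection*{General weak solutions}

Now let $u$ be any weak solution, and let $d<11$, that is, $p>1/3$. For a cell $\G$ of level $k$ over $I$ we define
$$\rho_\G=\Big(8^k\int_\G|u_k|^2\Big)^{1/2},\qquad b_\G=(4^kt_I)^{-6}\leq1,$$
$$\theta_\G=\min\Big\{1,\ \sup_\G\big(2^{-k}|u_k|+2^{-k(d+1)}|D^du_k|\big)\Big\}.$$
For a nonnegative family $f=(f_\G)$, indexed by the cells of all levels, we write
$$[f]_q=\sum_\G2^{-k(\G)}f_\G^q.$$
Let $\rho^+=\rho\,\one_{\{\rho>2\}}$. Since $|\G|\leq4\cdot32^{-k}$, we have $\rho_\G\leq2\theta_\G$ when $\theta_\G<1$. Hence, for $0<q\leq2$,
\begin{equation}\label{rho}
\rho\leq2\theta+\rho^+,\qquad[\rho^+]_q\leq[\rho]_2=\sum_{k\geq0}4^k\|u_k\|^2_{L^2((0,1)\times\R^3)}\leq C\DD.
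\end{equation}

\step{Step 1: A discrete inequality.} In this step the constants do not depend on $L$ or $\eta$. A cell $\G$ of level $k$ over $I$ is called \emph{regular} if it is good and $4^kt_I\geq2L$. This forces $k\geq3$. For such a cell, let
$$I^*=(t_I-L4^{-k},t_I],$$
and let $I^-$ be the first interval of level $k$ contained in $I^*$. If $\G'$ is a cell of level $j\geq k-3$ over an interval $J$ that meets $I^*$, we put
$$w(\G,\G')=\big(1+2^k|x_{\G'}-X_{a_\G}(t_J)|\big)^{-10}.$$
In all other cases, and whenever $\G$ is not regular, we put $w(\G,\G')=0$.

Let $\G$ be regular. We apply Proposition \ref{loc2} with $a=a_\G$. By Lemma \ref{lip}, every $(t,x)\in\G$ satisfies $|x-X_a(t)|\leq3\cdot2^{-k}$. Each interval $J$ as above has length at most $L4^{-k}$. It is therefore contained in $\widehat I$, and $a$ is tame on $J$. By Lemma \ref{lip} again,
$$W\leq Cw(\G,\G')\qquad\mbox{on }\G'.$$
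We average the inequality of Proposition \ref{loc2} over $s\in I^-$, noting that $4^k(t-s)\geq L-2$. We then split each integral that involves $u_j$ along the cells of level $j$. By the Cauchy-Schwarz inequality and (\ref{good}),
\begin{align*}
16^k\int_{\G'}|u_k|&\leq C\rho_{\G'}&&(j=k),\\
4^k\int_{\G'}m_a|u_j|&\leq C\sqrt\eta\,\rho_{\G'}&&(|j-k|\leq3),\\
8^k\int_{\G'}|u_j|^2&=8^{k-j}\rho_{\G'}^2&&(j\geq k-3).
\end{align*}
This shows that $\theta_\G\leq(K\rho+H(\rho^2))_\G$, where $K$ and $H$ are the nonnegative matrices
\begin{align*}
K(\G,\G')&=C\big(e^{-cL}\one_{\{J=I^-\}}+\sqrt\eta\,\one_{\{|j-k|\leq3\}}\big)\,w(\G,\G'),\\
H(\G,\G')&=C\,8^{k-j}\,w(\G,\G').
\end{align*}
On the cells that are not regular we use $\theta\leq1$. Altogether,
\begin{equation}\label{discrete}
\theta\leq K\rho+H(\rho^2)+\one_{\mathrm{bad}}+(2L)^6b.
\end{equation}

\step{Step 2: Bounds on $K$ and $H$.} Let $1/3<q\leq1$. Fix an interval $I$ of level $k$ and an interval $J$ of level $j\geq k-3$. For $\G$ over $I$ in the first sum, and $\G'$ over $J$ in the second, we claim that
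\begin{equation}\label{rowcol}
\sum_{\G'\ \mathrm{over}\ J}w(\G,\G')\leq C8^{j-k},\qquad\sum_{\G\ \mathrm{over}\ I}w(\G,\G')^q\leq C,
\end{equation}
with $C$ universal. The first bound holds because the points $x_{\G'}$ form a lattice of mesh $2^{-j}$. For the second one, the points $X_{a_\G}(t_I)$ lie in distinct dyadic cubes of side $2^{-k}$. By (\ref{gron}) on $\widehat I$, a ball of radius $2^{-k}$ then contains a bounded number of the points $X_{a_\G}(t_J)$. Since $10q>10/3>3$, the claim follows.

For a given $I$, at most $3L4^{j-k}$ intervals $J$ of level $j$ meet $I^*$. For a given $J$, there are at most $3L$ intervals $I$ of level $k$ such that $I^*$ meets $J$, and at most one with $I^-=J$. Moreover, if $w(\G,\G')\neq0$, then $t_J\geq t_I/2$, and so
\begin{equation}\label{bb}
b_{\G'}\leq2^6\,4^{6(k-j)}\,b_\G.
\end{equation}
Let $\varepsilon=e^{-cL/3}+L\eta^{1/6}$. These facts and the subadditivity of $z\mapsto z^q$ give
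$$K\one\leq C\varepsilon,\qquad Kb\leq C\varepsilon\,b,\qquad[2Kf]_q\leq C\varepsilon\,[f]_q,$$
where $C$ depends only on $d$. We fix $L$ large, and then $\eta$ small, so that $4L\eta\leq\delta^2$ and
\begin{equation}\label{K}
2K\one\leq\tfrac12,\qquad2Kb\leq\tfrac12b,\qquad[2Kf]_q\leq\tfrac12[f]_q.
\end{equation}

From now on the constants may depend on $L$, $\eta$ and $q$. By (\ref{rowcol}) and (\ref{bb}),
\begin{equation}\label{H1}
H(b^2)\leq Cb^2\sum_{i\geq-3}4^i\,4^{-12i}\leq Cb.
\end{equation}
By the second bound in (\ref{rowcol}),
\begin{equation}\label{H2}
[Hf]_q\leq\sum_{\G'}f_{\G'}^q\sum_\G2^{-k(\G)}H(\G,\G')^q\leq C[f]_q\sum_{i\geq-3}2^{(1-3q)i}\leq C[f]_q.
\end{equation}
The last series is the origin of the condition $q>1/3$.

\step{Step 3: Lowering the exponent.} We say that a family $f$ is of \emph{class} $q$ if $f\leq Cb+\sigma$ for some $\sigma\geq0$ with $[\sigma]_q\leq C\DD$, where $C$ depends only on $d$ and $q$. We claim the following.
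\begin{quote}
If $1/3<q\leq1$ and $\rho$ is of class $2q$, then $\theta$ and $\rho$ are of class $q'$ for every $q'\in[q,2]$.
\end{quote}
Indeed, let $\rho\leq Cb+\sigma$ with $[\sigma]_{2q}\leq C\DD$. From (\ref{discrete}), (\ref{rho}) and (\ref{H1}) we get
$$\theta\leq2K\theta+Cb+f,\qquad f=K\rho^++2H(\sigma^2)+\one_{\mathrm{bad}}.$$
By (\ref{rho}), (\ref{K}), (\ref{H2}) and Lemma \ref{packing}, we have $[f]_q\leq C\DD$. We now iterate the inequality. Since $\theta\leq1$, (\ref{K}) gives $(2K)^n\theta\leq2^{-n}$, and in the limit
$$\theta\leq2Cb+\widetilde\sigma,\qquad\widetilde\sigma=\min\Big\{1,\ \sum_{n\geq0}(2K)^nf\Big\},\qquad[\widetilde\sigma]_q\leq2[f]_q.$$
As $\widetilde\sigma\leq1$, we have $[\widetilde\sigma]_{q'}\leq[\widetilde\sigma]_q$. This proves the claim for $\theta$, and (\ref{rho}) gives it for $\rho$.

By (\ref{rho}), $\rho$ is of class $2$. The claim with $q=1$, and then with $q=1/2$, shows that $\rho$ is of class $q'$ for all $q'\in[1/2,2]$. A third application shows that $\theta$ is of class $q$ for every $q\in(1/3,1/2]$.

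\step{Step 4: Conclusion.} Since $p>1/3$, we can fix $q\in(1/3,1/2]$ with $q<p$. Then $\beta=4/q$ satisfies $d+1<\beta<12$. Write $\theta\leq Cb+\sigma$ with $[\sigma]_q\leq C\DD$. Let $\G_k$ be the cell of level $k$ that contains $(t,x)$, and define
$$\mu(t,x)=\Big(\sum_{k\geq0}16^k\sigma_{\G_k}^q\Big)^{1/4},\qquad\Lambda=\mu+m^{1/2}+t^{-1/2}.$$
Then
$$\int_0^1\!\!\int_{\R^3}\mu^4\,dx\,dt\leq4[\sigma]_q\leq C\DD.$$

Let $(t,x)\in\mathcal L$ with $\Lambda<\infty$, and let $2^k\geq\Lambda$. Then $k\geq0$ and $m(t,x)\leq4^k$. We have
$$|D^du_k(t,x)|\leq C2^{k(d+1)}\theta_{\G_k},$$
by the definition of $\theta$ if $\theta_{\G_k}<1$, and by (\ref{plow}) otherwise. Furthermore,
$$\theta_{\G_k}\leq C(2^{-k}t^{-1/2})^{12}+(2^{-k}\mu)^\beta\leq C(2^{-k}\Lambda)^\beta.$$
So (\ref{decay}) holds, and (\ref{sum}) gives, almost everywhere,
$$\Big(\sum_k|D^du_k|-Ct^{-\frac{d+1}2}\Big)_+^p\leq C(\mu^4+m^2).$$
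Integrating completes the proof of Theorem \ref{main}.\qed

\noindent{\bf Remark on the value 11.} Without an energy inequality, a solution might start from rest. Suppose that $u$ is a weak solution on $(0,\infty)$ with $u^0=0$ and $u\in L^2((0,\infty)\times\R^3)$, and that $\Sigma=\iint u\otimes u\,dx\,dt$ is not a multiple of the identity. We do not know whether such a solution exists.

By Duhamel's formula and dominated convergence, the Fourier transform of $16^{-k}u(4^{-k}t,2^{-k}\cdot)$ converges as $k\to-\infty$, boundedly on annuli, to
$$-ie^{-t|\xi|^2}\,\PP(\xi)\Sigma\xi\not\equiv0.$$
By Fatou's lemma, for all sufficiently negative $k$,
$$\int_{4^{-k}}^{4^{1-k}}\!\!\int_{\R^3}|D^du_k|^p\,dx\,dt\geq c\,2^{k(3p-1)},\qquad p=\frac4{d+1}.$$
So $\sum_k|D^du_k|\notin L^p((0,\infty)\times\R^3)$ when $d\geq11$. On the other hand, $u$ can be extended by zero to negative times and then delayed, which makes the threshold $Ct^{-(d+1)/2}$ arbitrarily small. The last assertion of Theorem \ref{main} would therefore fail for these delayed solutions. Extending it to all weak solutions for some $d\geq11$ thus requires excluding such a $u$.

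\section{Optimality}\label{sec_sharp}

This section contains the proof of Theorem \ref{sharp}. We use initial data whose vorticity is $\gamma^0(x)\,(-x_2,x_1,0)$, where $\gamma^0\in C_c^\infty(\R^3)$ is nonnegative and invariant under rotations about the $x_3$ axis. This class is stable under sums, translations along the axis, and the scaling (\ref{scaling}).

These data are axisymmetric without swirl, so the solution is global and belongs to $C([0,\infty);H^n)$ for all $n$ \cite{Lady,UY}. Its vorticity is $\omega=\gamma\,(-x_2,x_1,0)$ with $\gamma\geq0$. The norms $\|\gamma\|_{L^1}$ and $\|\gamma\|_{L^\infty}$ do not increase, and the impulse $\mathcal I=\int(x_1^2+x_2^2)\gamma\,dx$ is conserved; see \cite{FengSverak,GS}. Hence, for all $t$,
\begin{equation}\label{ring}
\|\omega(t)\|^2_{L^2}\leq\|\gamma^0\|_{L^\infty}\,\mathcal I,\qquad\|\omega(t)\|^2_{L^1}\leq\|\gamma^0\|_{L^1}\,\mathcal I.
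\end{equation}

\step{Step 1: One strong ring.} Fix a datum in this class with unit $L^2$ norm, multiply it by $A\geq1$, and let $u$ be the corresponding solution. The constants in this step do not depend on $A$. By (\ref{ring}) and the energy equality, there is $t_1>0$ such that $\|u(t)\|_{L^2}\geq A/2$ for $t\leq t_1$. By (\ref{ring}) and Bernstein's inequality,
$$\|u_k(t)\|_{L^1}\leq CA\,2^{-k},\qquad\|u_k(t)\|_{L^2}\leq CA\min(2^{-k},2^{k/2}).$$
So for each $t\leq t_1$ there is $k$ with $|k|\leq C$ and $\|u_k(t)\|_{L^2}\geq cA$. For this $k$,
$$\|u_k(t)\|_{L^\infty}\geq\frac{\|u_k(t)\|_{L^2}^2}{\|u_k(t)\|_{L^1}}\geq cA.$$
The block $u_k$ is the convolution of $D^du$ with a Schwartz function. For $p\geq1$ and $t_1/2\leq t\leq t_1$, we deduce that $cA\leq C(\|f_u(t)\|_{L^p}+\kappa)$. Thus, for $A$ large,
\begin{equation}\label{lower}
\int_{t_1/2}^{t_1}\int_{\R^3}f_u^p\,dx\,dt\geq cA^p.
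\end{equation}
Since $\DD\leq A^2/2$, this already shows that (\ref{est}) fails for $d<1$, even on a fixed time interval away from $0$.

Now take $\ell=A^{-2}$ in (\ref{scaling}). Then $\|u^\ell(0)\|_{L^2}=1$, and
$$\int_0^\infty\!\!\int_{\R^3}f_{u^\ell}^p=\ell^{5-(d+1)p}\int_0^\infty\!\!\int_{\R^3}f_u^p\geq cA^{(2d+3)p-10}.$$
Letting $A\to\infty$ proves the theorem for $d<1$.

\step{Step 2: Distant rings.} Fix $A$ and $u$ such that (\ref{lower}) holds with $p=1$. There are $c_0>0$ and a compact set $E\subset(0,\infty)\times\R^3$ of positive measure on which $f_u\geq2c_0$. Given scales $\ell_1,\dots,\ell_N$, let $U_R$ be the solution with datum
$$\sum_{i=1}^Nu^{\ell_i}(0,\,\cdot-iRe_3).$$
As $R\to\infty$, we have $\|U_R(0)\|_{L^2}^2\to A^2\sum_i\ell_i$.

By (\ref{ring}), $U_R$ is bounded in $L^\infty(0,\infty;H^1)$, uniformly in $R$. The standard higher energy estimates then bound $U_R$ and $\dt U_R$ in every $H^n$ on bounded time intervals. Any weak limit of $U_R(t,\cdot+iRe_3)$ is therefore a strong solution with datum $u^{\ell_i}(0)$, and so it equals $u^{\ell_i}$. By the same bounds, $D^dU_R(t,\cdot+iRe_3)$ converges to $D^du^{\ell_i}$ locally uniformly in $(t,x)$. Hence, for $R$ large, there are $N$ disjoint sets, of measures $\ell_i^5|E|$, on which respectively
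$$f_{U_R}>c_0\,\ell_i^{-d-1}.$$

\step{Step 3: Choice of the scales.} Let $\nu$ be a large integer. For each $j$ with $\nu<j\leq2\nu$, we use the scale $2^{-j}$ exactly $\lfloor2^j/(2\nu A^2)\rfloor$ times. For $R$ large, the solution $U=U_R$ satisfies $\|U(0)\|_{L^2}\leq1$ and
$$\big|\{f_U>c_0\,2^{j(d+1)}\}\big|\geq\frac c\nu\,2^{-4j},\qquad\nu<j\leq2\nu,$$
with $c$ independent of $\nu$. Consequently
$$\|f_U\|^q_{L^{p,q}}=p\int_0^\infty\lambda^{q-1}|\{f_U>\lambda\}|^{q/p}\,d\lambda\geq c\,\nu^{-q/p}\sum_{j=\nu+1}^{2\nu}2^{jq(d+1-4/p)}.$$
The right-hand side tends to infinity with $\nu$ if $q=p>4/(d+1)$, and also if $q<p=4/(d+1)$. This proves the theorem for $d\geq1$.\qed

\end{document}
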